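\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{problem}{Problem}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\Hreg}{H_{\mathrm{reg}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
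\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title[GV invariants as Euler characteristics]
{Gopakumar--Vafa invariants as Euler characteristics of moduli of
one-dimensional sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the Gopakumar--Vafa invariants of a projective Calabi--Yau
threefold, in every genus and every curve class, are given by weighted
Euler characteristics of Brill--Noether loci of one-dimensional sheaves.
The weight is an integer attached to each sheaf, equal to the Behrend
function when the sheaf is indecomposable. Explicit versions are proved
for local toric surfaces and local curves.
\end{abstract}

\maketitle

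\section{Introduction}

Let $X$ be a smooth complex projective threefold with trivial canonical
bundle and $H^1(X,\cO_X)=0$. Write $K^g_\beta$ for its Gromov--Witten
invariant of genus $g$ and class $\beta\in H_2(X,\bZ)$. The
Gopakumar--Vafa invariants $N^g_\beta$ are the rational numbers
determined by
\begin{equation}\label{eqn:GV}
 \sum_{\beta\neq0}\sum_{g\geq0}K^g_\beta\, t^{2g-2}Q^\beta
 =\sum_{\beta\neq0}\sum_{g\geq0}\sum_{k\geq1}\frac{N^g_\beta}{k}
 \Bigl(2\sin\frac{kt}{2}\Bigr)^{2g-2}Q^{k\beta}.
\end{equation}
As in \cite{Pe}, we put $\widehat N^g_\beta=(-1)^{g-1}N^g_\beta$.

The prediction of \cite{GV} has two halves. The first is that the
$N^g_\beta$ are integers which vanish for large $g$. Peng \cite{Pe}
proved this for canonical bundles of toric Fano surfaces, and Konishi
\cite{Ko} for toric Calabi--Yau threefolds. In the compact case,
integrality is due to Ionel--Parker \cite{IP} and vanishing to
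Doan--Ionel--Walpuski \cite{DIW}. The second half says what the integers
are: they count D-branes, that is, one-dimensional sheaves on $X$. The
introduction of \cite{Pe} records this expectation, which we state as
follows.

\begin{problem}\label{prob}
Express $N^g_\beta$, for all $g$ and $\beta$, by Euler characteristics of
moduli of one-dimensional sheaves of class $\beta$.
\end{problem}

In genus zero, Katz \cite{Ka} proposed the Euler characteristic of the
moduli space of stable sheaves, weighted by the Behrend function
\cite{Be}. For an irreducible class $\beta$, Pandharipande and Thomas
\cite{PT3} treated all genera: in that case a stable pair is a stable
sheaf $F$ with a point of $\bP H^0(F)$, so one weights $F$ by $h^0(F)$ as
well. For other classes this argument breaks down. Stable pairs are then
no longer arbitrary sections, and the invariants $N^g_\beta$ appear only
in the logarithm of their generating series.

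A different proposal, developed in \cite{HST,KL} and completed by
Maulik and Toda \cite{MT}, uses perverse cohomology of vanishing cycles.
Its agreement with stable pairs is proved in \cite{MT} for irreducible
cycles on local surfaces, and by Zhao \cite{Zh} for local del Pezzo
surfaces. We know of no published solution of Problem \ref{prob} which
covers all classes on an arbitrary $X$.

In this paper we give such a solution. We show that the formula with
$h^0(F)$ holds in every class, once stability is dropped and the Behrend
function is corrected at decomposable sheaves. Let $\cU_{\beta,n}$ be the
set of isomorphism classes of pure one-dimensional sheaves $F$ with
$[F]=\beta$ and $\chi(F)=n$, all of whose nonzero pure quotients have a
nonzero section. This is a constructible set, empty for $n\ll0$. In
Definition \ref{def:b} we attach a number $b(F)$ to every pure
one-dimensional sheaf. It is computed from the indecomposable summands
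of $F$ and their iterated extensions, and involves no section,
polarization or orientation. Write $\int\cdots de$ for integration with
respect to the Euler characteristic. Our main result is:

\medskip
{\bf Theorem \ref{thm:main}.}\ \ {\it The function $b$ is locally
constructible and takes integer values. On indecomposable sheaves it is
the Behrend function of the moduli stack. For every $\beta\ne0$,
\[
 \sum_{g\geq0}\widehat N^g_\beta\,(q^{1/2}-q^{-1/2})^{2g-2}
 =\sum_{n\in\bZ}q^n\int_{\cU_{\beta,n}}b(F)\,h^0(F)\,de .
\]}

No logarithm and no other curve class occurs in this identity. It makes
each $N^g_\beta$ an explicit integer combination of the $b$-weighted
Euler characteristics of the Brill--Noether loci $\{h^0\geq r\}$
(Corollary \ref{cor:explicit}). We do not compare $b$ with the perverse
sheaves of \cite{MT}, and we make no claim about their conjecture. The
passage from stable pairs to \eqref{eqn:GV} uses the theorem of Pardon
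\cite{Pa} and the vanishing theorem of \cite{DIW}.

For the local toric surfaces of \cite{Pe} the weight is elementary: it
depends only on multiplicities, intersection numbers and dimensions of
Hom spaces (Theorem \ref{thm:surface}). For the local curve
$T^*C\times\bA^1$ it can be summed out. There we find that the integrals
of $h^0$ over the indecomposable vector bundles on $C$ give the
$E$-polynomial of the twisted character variety of $C$ (Theorem
\ref{thm:curve}).

The proof has two parts. First, we take the Hall algebra logarithm of
Joyce and Song \cite{JS}, but grade it by the isomorphism class of the
associated graded sheaf instead of by the Chern character. It still has
only a simple pole (Theorem \ref{thm:nopole}), and the residue defines
$b$. The function $h^0$ is not additive in exact sequences, but it is
additive for this finer grading. This allows us to take the logarithm of
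the stable pair series in closed form (Theorem \ref{thm:pairs}). Second,
we prove that $b$ is integral at every sheaf, however unstable. We show
that the nilpotent endomorphisms of a sheaf only twist a generating
series by a quadratic form, and that such twists preserve integrality
(Theorem \ref{thm:twist}). This reduces the question to symmetric
quivers, where we use results of Kontsevich--Soibelman \cite{KS} and
Meinhardt--Reineke \cite{MR}.

Section 2 sets up the Hall algebra. The weight $b$ is constructed in
section 3 and compared with stable pairs in section 4. Section 5 proves
its integrality and the main theorem. Local surfaces and local curves are
the subject of section 6. A combinatorial estimate is left to the
appendix.

\section{Preliminaries}

\subsection{Sheaves and Euler characteristics}

From now on a \emph{sheaf} is a coherent sheaf which is either zero or
pure of dimension one. Degrees of curve classes are taken with respect to
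some ample line bundle. Let $\cM$ be the stack of sheaves on $X$, and
$\nu$ its Behrend function \cite[\S4]{JS}. By the Krull--Schmidt theorem,
every sheaf is a direct sum of indecomposable sheaves in an essentially
unique way.

A map from a coherent sheaf $V$ to a sheaf $F$ is \emph{generically
surjective} if its cokernel has finite support. Saturating the image,
we see that any map $V\to F$ factors uniquely as
\begin{equation}\label{eqn:sat}
 V\longrightarrow F'\subset F,\qquad
 V\to F'\ \text{generically surjective},\quad F/F'\ \text{pure or zero}.
\end{equation}

A set of isomorphism classes of $\bC$-points of a stack is
\emph{constructible} if it is a finite union of locally closed substacks
of finite type. All our stacks have affine stabilizers. Constructible
sets then have an Euler characteristic $e$, in which each point counts
once regardless of its stabilizer. It is called the na\"\i ve Euler
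characteristic in \cite[\S4]{J1}, where the Fubini theorem is proved:
integration of a constructible function along the fibres of a morphism
gives a constructible function with the same integral.

\subsection{The Hall algebra}

Let $K(\mathrm{St}/\cM)$ be the Grothendieck group of stacks of finite
type over $\cM$, with the Hall product $*$ of \cite{B1}. In a product the
first factor is the subsheaf. Let $\bL$ be the class of $\bA^1$. We put
\[
 \Lambda=\bQ[[\hbar]],\qquad \bL=e^{\hbar},\qquad
 H=K(\mathrm{St}/\cM)\otimes_{\bZ[\bL]}\bQ((\hbar)).
\]
The $\Lambda$-span of the classes $[Y\to\cM]$, with $Y$ a variety, is
denoted by $\Hreg$. Its elements are called \emph{regular}.

We normalize the virtual Poincar\'e series of a stack so that $\bA^1$
goes to $e^\hbar$ and a variety $Y$ goes to $e(Y)+O(\hbar)$. Weighting it
by $\nu$ gives a linear map $H\to\bQ((\hbar))$. On regular elements we
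may set $\hbar=0$, and we obtain
\[
 I:\Hreg\to\bQ,\qquad I([Y\to\cM])=\int_Y\nu\,de .
\]
The Euler form vanishes on one-dimensional sheaves on a threefold. So
\cite[Theorems 5.1 and 5.2]{B1}, which rest on the Behrend function
identities of \cite{JS}, say the following.
\begin{enumerate}
\item[(H1)] $\Hreg$ is a subring of $H$, and
$[a,a']\in\hbar\Hreg$ for all $a,a'\in\Hreg$.
\item[(H2)] $I$ is a ring homomorphism, and $I(\hbar^{-1}[a,a'])=0$ for
all $a,a'\in\Hreg$.
\end{enumerate}

\subsection{Infinite series}

We use two kinds of series with coefficients in $H$. The first are power
series in $y=(y_1,\dots,y_l)$. The second are series
$\sum a_{\beta,n}q^nQ^\beta$, graded by the degree of $\beta$, in which
$\beta$ is effective and $n$ is bounded below for each $\beta$. A series
is regular if its coefficients are, and $I$ is applied to the
coefficients.

\begin{definition}
A series $A$ whose term of degree zero is $1$ is \emph{semi-classical} if
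$\hbar\log A$ is regular. In this case we put $\cW(A)=I(\hbar\log A)$.
\end{definition}

\begin{lemma}\label{lemma:ratio}
Let $A$ be semi-classical, let $R$ be regular with no term of degree
zero, and let $A'=\exp(\log A+R)$. Then $A'*A^{-1}$ is regular, and
$I(A'*A^{-1})=\exp I(R)$.
\end{lemma}

\begin{proof}
Put $\epsilon=\log A$ and $U(s)=e^{s(\epsilon+R)}*e^{-s\epsilon}$. In each
degree $U(s)$ is a polynomial in $s$, and
\[
 \partial_sU=U*e^{s\ad\epsilon}(R).
\]
By (H1), $\ad\epsilon$ preserves regular series. So $U$ is regular, by
induction on the degree. By (H2), $\partial_sI(U)=I(U)I(R)$. Since
$U(0)=1$, the lemma follows on setting $s=1$.
\end{proof}

\section{The weight function}

\subsection{Absence of poles}

In this subsection the sheaves may live on any smooth projective variety.
Let $\cF_k$ be the stack of filtrations
$0=E_0\subset E_1\subset\dots\subset E_k=E$ whose successive quotients are
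nonzero sheaves. It maps to the stack of sheaves in two ways, by $E$ and
by $\gr E=\bigoplus_jE_j/E_{j-1}$.

Let $\cY\subset\cF_k$ be constructible. Let $\cY^{(r)}$ be the stack of
objects of $\cY$ with an ordered decomposition
$E=E^1\oplus\dots\oplus E^r$ into nonzero summands, compatible with the
filtration. Let $\cY^{(r)}_{\beta_1,\dots,\beta_r}$ be the part where
$[E^a]=\beta_a$. For a rational polynomial function $w$ of the curve class,
with $\deg w\leq2$ and $w(0)=0$, define
\[
 \pi_w(\cY)=\sum_{r\geq1}\frac{(-1)^{r-1}}{r}\sum_{\beta_1,\dots,\beta_r}
 \bL^{w(\beta_1)+\dots+w(\beta_r)}
 \bigl[\cY^{(r)}_{\beta_1,\dots,\beta_r}\to\cY\bigr].
\]
This is a finite sum in $K(\mathrm{St}/\cY)\otimes\bQ((\hbar))$. The next
result is a form of Joyce's no-poles theorem \cite{J2}. The use of
decompositions follows Behrend and Ronagh \cite{BR}. We give a proof
because we need the statement over $\cY$ and with the weight $w$.

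\begin{thm}\label{thm:nopole}
$\hbar\,\pi_w(\cY)$ is a $\Lambda$-linear combination of classes of
varieties over $\cY$.
\end{thm}

\begin{proof}
We may assume that $\cY$ is locally closed and that the Hilbert polynomial
of $E$ is constant. Choose $\ell$ so that all $E(\ell)$ are globally
generated without higher cohomology, and let $d=h^0(E(\ell))$. Let
$Y\to\cY$ be the principal $\GL_d$-bundle of bases of $H^0(E(\ell))$. The
stabilizers of the stack $Y$ are trivial, so it is stratified by
varieties. At $p\in Y$ the endomorphisms of the filtered sheaf form a
subalgebra $R_p$ of the $d\times d$ matrices. The stabilizer of $p$ in
$\GL_d$ is $R_p^\times$.

For a partition $\Pi$ of the set $\{1,\dots,d\}$, let $D_\Pi$ be the
algebra of diagonal matrices which are constant on each block. Let
$Y^\Pi=\{p:D_\Pi\subset R_p\}$. Suppose the blocks have sizes
$d_1,\dots,d_r$. The part of $\cY^{(r)}$ where $h^0(E^a(\ell))=d_a$ is
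equivalent on $\bC$-points to $[Y^\Pi/\prod_a\GL_{d_a}]$. There are
$d!/\prod_ad_a!$ ordered set partitions with these block sizes. Therefore
\begin{equation}\label{eqn:abel}
 \pi_w(\cY)=\frac{1}{d!\,(\bL-1)^d}\sum_\Pi(-1)^{|\Pi|-1}(|\Pi|-1)!\,
 [Y^\Pi]\prod_{J\in\Pi}\bL^{w(\beta_J)}u(|J|).
\end{equation}
Here $\beta_J$ is the class of the summand cut out by the block $J$, the
space $Y^\Pi$ is split according to these classes, and
$u(j)=j!\,(\bL-1)^j/[\GL_j]$.

The diagonal matrices in $R_p$ form an algebra $D_{\Pi_0}$ for a unique
$\Pi_0$. Moreover $p\in Y^\Pi$ exactly when $\Pi$ is coarser than $\Pi_0$.
Let $Y_0\subset Y$ be the locus with a given $\Pi_0$, having $c$ blocks,
and with given classes of the corresponding $c$ summands. The diagonal
torus acts on $Y_0$ with constant stabilizer $D_{\Pi_0}^\times$. A
complementary subtorus $T$ acts freely, so
$[Y_0]=(\bL-1)^{d-c}[Y_0/T]$ over $\cY$, and $Y_0/T$ is stratified by
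varieties. The contribution of $Y_0$ to \eqref{eqn:abel} is thus
\[
 \frac{[Y_0/T]}{d!\,(\bL-1)^{c}}
 \sum_{\Pi\text{ coarser than }\Pi_0}(-1)^{|\Pi|-1}(|\Pi|-1)!
 \prod_{J\in\Pi}\bL^{w(\beta_J)}u(|J|).
\]
With $\phi(z)=\log\bigl((e^z-1)/z\bigr)$ we have
\[
 \log\bigl(\bL^{w(\beta)}u(j)\bigr)
 =\hbar\,w(\beta)-\hbar\binom j2
 +\sum_{i=1}^j\bigl(\phi(\hbar)-\phi(i\hbar)\bigr).
\]
This vanishes at $\hbar=0$. Its coefficient of $\hbar^a$ is a polynomial
in $(\beta,j)$ of degree at most $a+1$, without constant term. By Theorem
\ref{thm:cumulant}, the sum over $\Pi$ is divisible by $\hbar^{c-1}$.
\end{proof}

\subsection{The function $b$}

We return to $X$. Let $Z$ be a constructible set of nonzero sheaves, and
let $\cF_k(Z)\subset\cF_k$ be the locus where $\gr E\in Z$. It is
constructible, because the direct summands of a bounded family of sheaves
form a bounded family. Put
\[
 \epsilon_Z=\sum_{k\geq1}\frac{(-1)^{k-1}}{k}
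 \bigl[\cF_k(Z)\xrightarrow{\ E\ }\cM\bigr]\in H .
\]
Let $\delta_F=[B\Aut F\to\cM]$. When $Z$ is a single sheaf $F$, we get
\begin{equation}\label{eqn:epsF}
 \epsilon_F=\sum_{k\geq1}\frac{(-1)^{k-1}}{k}
 \sum_{G_1\oplus\dots\oplus G_k\cong F}\delta_{G_1}*\dots*\delta_{G_k},
\end{equation}
a finite sum over sequences of isomorphism classes of nonzero sheaves.

\begin{prop}\label{prop:measure}
The element $\hbar\epsilon_Z$ is regular. The function
$\bar b(F)=I(\hbar\epsilon_F)$ is locally constructible, and
$I(\hbar\epsilon_Z)=\int_Z\bar b\,de$.
\end{prop}

\begin{proof}
We first show that in $H$
\begin{equation}\label{eqn:shuffle}
 \sum_{k\geq1}\frac{(-1)^{k-1}}{k}\bigl[\cF_k(Z)^{(r)}\to\cM\bigr]=0
 \qquad(r\geq2).
\end{equation}
In a decomposed filtration, the summand $E^a$ jumps along a nonempty
subset of $\{1,\dots,k\}$, of size $k_a$ say. These $r$ subsets cover
$\{1,\dots,k\}$. For a given covering, we get the locus in
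$\prod_a\cF_{k_a}$ where $\bigoplus_a\gr E^a\in Z$. Its class in $H$
depends only on $k_1,\dots,k_r$. The number of coverings with these sizes
is the coefficient of $\prod_az_a^{k_a}$ in $(\prod_a(1+z_a)-1)^k$. So the
total coefficient of this class in \eqref{eqn:shuffle} is that of
$\prod_az_a^{k_a}$ in $\sum_a\log(1+z_a)$, which is zero.

It follows that $\epsilon_Z$ is the image in $H$ of
$\sum_k\frac{(-1)^{k-1}}{k}\pi_0(\cF_k(Z))$. Apply Theorem
\ref{thm:nopole}. Its conclusion holds over $\cF_k(Z)$, so it can be
restricted to $\cF_k(Z')$ for any constructible $Z'\subset Z$. Hence there
are finitely many $c_j\in\Lambda$, and varieties $Y_j$ carrying families of
filtered sheaves, such that for every such $Z'$
\[
 \hbar\epsilon_{Z'}=\sum_jc_j\,\bigl[Y_j\cap\gr^{-1}(Z')\to\cM\bigr].
\]
Taking $Z'=\{F\}$ gives
$\bar b(F)=\sum_jc_j(0)\int_{Y_j\cap\gr^{-1}(F)}\nu(E)\,de$. The remaining
assertions follow from the Fubini theorem.
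\end{proof}

\begin{definition}\label{def:b}
Let $\mu$ be the M\"obius function. For a nonzero sheaf $F$ put
\[
 b(F)=\sum_{F\cong G^{\oplus k}}\frac{\mu(k)}{k^2}\,\bar b(G),
 \qquad\text{so that}\qquad
 \bar b(F)=\sum_{F\cong G^{\oplus k}}\frac{b(G)}{k^2}.
\]
\end{definition}

If $F$ is indecomposable, then $\epsilon_F=\delta_F$, and $[\Aut F]$ is
$\bL-1$ times a power of $\bL$. Hence
\begin{equation}\label{eqn:indec}
 b(F)=\nu(F)\qquad(F\text{ indecomposable}).
\end{equation}
If $F=F_1\oplus F_2$ with $F_1\not\cong F_2$ indecomposable, then
\eqref{eqn:epsF} gives
\[
 b(F)=-\frac12\sum_{i\neq j}\Bigl(\hom(F_i,F_j)\,\nu(F)
 +\int_{\bP\Ext^1(F_i,F_j)}\nu\,de\Bigr).
\]
Here and below $\hom$ and $\ext^i$ denote dimensions.

\section{Stable pair invariants}

\subsection{Torsion classes}

A stable pair is a sheaf with a generically surjective section. Stable
pairs with invariants $(\beta,n)$ form a projective scheme
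$P_n(X,\beta)$, empty for $n\ll0$ \cite{PT1}. Let $P_{n,\beta}$ be its
Euler characteristic weighted by its own Behrend function. We use the
series
\[
 Z(q,Q)=\sum_{\beta,n}P_{n,\beta}\,(-q)^nQ^\beta .
\]

\begin{definition}
A \emph{torsion class} is a class $\cT$ of sheaves, containing $0$ and
closed under extensions and pure quotients, such that each
$\cT_{\beta,n}$ is constructible and $\cT_{\beta,n}=\emptyset$ for fixed
$\beta$ and $n\ll0$.
\end{definition}

A torsion class is closed under direct sums and direct summands. Let $\cU$
be the class of sheaves all of whose nonzero pure quotients have a nonzero
section.

\begin{lemma}\label{lemma:U}
$\cU$ consists of the iterated extensions of sheaves underlying stable
pairs. It is a torsion class.
\end{lemma}

\begin{proof}
Closure under pure quotients is clear. Let $G$ be a nonzero pure quotient
of an extension of $F''\in\cU$ by $F'\in\cU$. Either the image of $F'$ in
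$G$ is nonzero, or $G$ is a quotient of $F''$. In both cases $G$ has a
nonzero section. So $\cU$ is closed under extensions.

A generically surjective section stays nonzero in every nonzero pure
quotient, so the sheaf of a stable pair lies in $\cU$. Conversely, apply
\eqref{eqn:sat} to a nonzero section of $F\in\cU$. Then $F'$ underlies a
stable pair, and $F/F'\in\cU$ has smaller degree. This proves the first
assertion by induction. For fixed $(\beta,n)$ only finitely many sequences
of invariants of the factors are possible, and none for $n\ll0$. So
$\cU_{\beta,n}$ is the image of a stack of finite type, and is empty for
$n\ll0$.
\end{proof}

\subsection{Explicit formula for the logarithm}

\begin{thm}\label{thm:pairs}
Let $\cT$ be any torsion class containing $\cU$. Then
\[
 \log Z(q,Q)=\sum_{k\geq1}\frac1k\sum_{\beta\neq0}\sum_{n}
 q^{kn}Q^{k\beta}\int_{\cT_{\beta,n}}b(F)\,h^0(F)\,de .
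\]
\end{thm}

\begin{proof}
Let $\cT^r_{\beta,n}\subset\cT_{\beta,n}$ be the locus where $h^0=r$.
Consider the series
\begin{gather*}
 A=\sum_{\beta,n,r}[\cT^r_{\beta,n}\to\cM]\,q^nQ^\beta,\qquad
 A'=\sum_{\beta,n,r}\bL^r\,[\cT^r_{\beta,n}\to\cM]\,q^nQ^\beta,\\
 P=\sum_{\beta,n}[P_n(X,\beta)\to\cM]\,q^nQ^\beta .
\end{gather*}
The series $A'$ is the class of the stack of sheaves in $\cT$ with an
arbitrary section. By \eqref{eqn:sat}, such an object is the same as a
stable pair $\cO_X\to F'$ with an extension of a sheaf in $\cT$ by $F'$.
Hence $A'=P*A$, as in \cite[\S4]{B2}. By \cite[Theorem 3.1]{B2}, the
Behrend function of $P_n(X,\beta)$ is the pullback of $(-1)^n\nu$. So
\[
 Z=I(P)=I(A'*A^{-1}).
\]

The $k$-th power of $A'-1$ is the class of the filtrations in $\cF_k$ with
all quotients in $\cT$, each weighted by
\[
 \prod_j\bL^{h^0(E_j/E_{j-1})}=\bL^{h^0(\gr E)}.
\]
All quotients lie in $\cT$ if and only if $\gr E$ does. Therefore
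\[
 \log A'=\sum_{\beta\ne0,\,n,\,r}\bL^r\,\epsilon_{\cT^r_{\beta,n}}q^nQ^\beta,
 \qquad
 \log A=\sum_{\beta\ne0,\,n,\,r}\epsilon_{\cT^r_{\beta,n}}q^nQ^\beta .
\]
By Proposition \ref{prop:measure}, $A$ is semi-classical. Since
$\bL^r-1=r\hbar+O(\hbar^2)$, the difference $R=\log A'-\log A$ is regular.
Lemma \ref{lemma:ratio} now gives
\[
 \log Z=I(R)=\sum_{\beta\neq0,\,n}q^nQ^\beta
 \int_{\cT_{\beta,n}}\bar b(F)\,h^0(F)\,de .
\]
Finally, express $\bar b$ through $b$. The map $G\mapsto G^{\oplus k}$ is
injective on isomorphism classes and multiplies $\beta$, $n$ and $h^0$ by
$k$. Also $G\in\cT$ if and only if $G^{\oplus k}\in\cT$. This gives the
stated formula.
\end{proof}

\section{The integrality of the weight function}

\subsection{Twisting theorem}

Let $\Li_2(z)=\sum_{k\geq1}z^k/k^2$. Call a series in $\bQ[[y]]$
\emph{integral} if it has the form $\sum_{m\neq0}c_m\Li_2(y^m)$ with all
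$c_m\in\bZ$.

\begin{thm}\label{thm:twist}
Let $\tau$ be a symmetric bilinear form on $\bZ^l$ with integer values,
and $\lambda$ a rational linear form. Let $A=\sum_ma_my^m$ be
semi-classical. Then
\[
 A^{\tau,\lambda}=\sum_m(-\bL^{1/2})^{\tau(m,m)}\bL^{\lambda(m)}a_my^m
\]
is semi-classical. Moreover $\cW(A^{\tau,\lambda})$ is integral if and only
if $\cW(A)$ is.
\end{thm}

\begin{proof}
Extend the scalars from $\Lambda$ to the flat $\Lambda$-algebra
$\bQ[s][[\hbar]]$. Put
\[
 \sigma(m)=\tfrac12\tau(m,m)+\lambda(m),\qquad
 A_s=\sum_me^{s\hbar\sigma(m)}a_my^m,\qquad
 \eta=\hbar\log A_s=\sum_m\eta_my^m .
\]
Let $D_i=y_i\,\partial/\partial y_i$. If $D$ is $D_i$ or $\partial_s$, then
\begin{equation}\label{eqn:dexp}
 \hbar\,(DA_s)*A_s^{-1}
 =\sum_{k\geq0}\frac{(\hbar^{-1}\ad\eta)^k}{(k+1)!}\,D\eta .
\end{equation}
Write $p_i$ for this series when $D=D_i$. From
$\partial_sA_s=\hbar\,\sigma(D_1,\dots,D_l)A_s$ we get
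\begin{equation}\label{eqn:flow}
 \hbar\,(\partial_sA_s)*A_s^{-1}
 =\frac12\sum_{i,j}\tau_{ij}\,(p_j*p_i+\hbar D_ip_j)
 +\hbar\sum_i\lambda_ip_i .
\end{equation}
Suppose that $\eta$ is regular in degrees less than $|m|=\sum_im_i$. By
\eqref{eqn:dexp} and (H1), the coefficient of $y^m$ in \eqref{eqn:flow}
says that $\partial_s\eta_m-\hbar\sigma(m)\eta_m$ is regular. Multiply by
$e^{-s\hbar\sigma(m)}$ and integrate from $s=0$, where $\eta_m$ is regular.
We find that $\eta_m$ is regular. So $A_s$ is semi-classical.

Apply $I$ to \eqref{eqn:flow}. By (H2), the series $\cW_s=I(\eta)$
satisfies
\[
 \partial_s\cW_s=\frac12\sum_{i,j}\tau_{ij}\,(D_i\cW_s)(D_j\cW_s).
\]
This equation determines $\cW_s$ from $\cW_0$, degree by degree. The series
$A^{\tau,\lambda}$ is $A_1$ with $y_i$ replaced by $(-1)^{\tau_{ii}}y_i$.
So it is semi-classical, and $\cW(A^{\tau,\lambda})$ depends only on
$\cW(A)$ and $\tau$.

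Now we use \cite[\S6.1, Theorem 9]{KS}. It states that the twist by
$(-\bL^{1/2})^{\tau(m,m)}$ preserves the set of scalar series of the form
\begin{equation}\label{eqn:adm}
 \exp\Bigl(\sum_{m\neq0}\sum_{k\geq1}
 \frac{\omega_m(\bL^{k/2})}{k\,(\bL^k-1)}\,y^{km}\Bigr),
 \qquad \omega_m\in\bZ[z,z^{-1}].
\end{equation}
Such a series is semi-classical, with
$\cW=\sum_m\omega_m(1)\Li_2(y^m)$. If $\cW(A)=\sum_mc_m\Li_2(y^m)$ is
integral, we may compute $\cW(A^{\tau,\lambda})$ with $\lambda=0$ and with
$A$ replaced by \eqref{eqn:adm} for $\omega_m=c_m$. The result is
integral. For the converse, twist by $-\tau$ and $-\lambda$.
\end{proof}

\subsection{A quiver model}

Fix pairwise non-isomorphic indecomposable sheaves $F_1,\dots,F_l$ on $X$.
For $m,m'\in\bZ^l_{\geq0}$ put
\begin{gather*}
 F^m=\bigoplus_iF_i^{\oplus m_i},\qquad G_m=\prod_i\GL_{m_i},\\
 \rho_{ij}=\hom(F_i,F_j)-\delta_{ij},\qquad
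 \rho(m,m')=\sum_{i,j}\rho_{ij}m_im'_j .
\end{gather*}
The radical of the endomorphism algebra of $F^m$ has dimension
$\rho(m,m)$. Hence
\begin{equation}\label{eqn:aut}
 [\Aut F^m]=\bL^{\rho(m,m)}[G_m].
\end{equation}

Let $\Gamma_0$ be the quiver with $\ext^1(F_i,F_j)$ arrows from $i$ to $j$.
Its space of representations of dimension $m$ is $\Ext^1(F^m,F^m)$. We
recall the deformation theory of \cite[\S\S4--5]{To}. Hodge theory on
locally free resolutions of the $F_i$ gives a convergent cyclic minimal
model $(\Ext^*(F_i,F_j),\mathfrak m_k)$ of their Dolbeault dg category. It
has the following properties.
\begin{enumerate}
\item[(T1)] There is a convergent potential on $\Gamma_0$, with trace $f_m$
in dimension $m$, such that the Maurer--Cartan equation
$\sum_k\mathfrak m_k(u,\dots,u)=0$ on $\Ext^1(F^m,F^m)$ defines the
critical locus $\Crit f_m$.
\item[(T2)] Twisting the resolution of $F^m$ by a solution $u$ gives a
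sheaf $\Phi(u)$. Near $u=0$, the analytic map $\Phi:\Crit f_m\to\cM$ is
smooth of relative dimension $\dim\Aut F^m$.
\end{enumerate}
These two facts need no stability. In \cite{To} stability is used to go
further and obtain an isomorphism of stacks, which we do not use.

Let $\Gamma$ be $\Gamma_0$ with $\rho_{ji}$ new arrows from $i$ to $j$. By
Serre duality and $\chi(F_i,F_j)=0$,
\[
 \ext^1(F_i,F_j)+\rho_{ji}=\ext^1(F_j,F_i)+\rho_{ij}.
\]
So $\Gamma$ is a symmetric quiver. Let $\mathrm{Rep}_m$ be its space of
representations of dimension $m$, and put
$\langle m,m\rangle=\dim G_m-\dim\mathrm{Rep}_m$. We extend $f_m$ and
$\Phi$ by ignoring the new arrows.

Let $\cN$ be the abelian category of nilpotent representations of $\Gamma$
which satisfy the Maurer--Cartan equation. For $M\in\cN$ all the series
above are finite, and $\Phi(M)$ is the total object of a twisted complex.
Thus $\Phi$ is an exact linear functor from $\cN$ to sheaves, which sends
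the simple object at $i$ to $F_i$. On objects of bounded dimension it is a
tensor product over a finite-dimensional algebra, so it is algebraic in
families.

For a holomorphic function $f$ on a manifold, let $\varphi_f(p)$ be $1$
minus the Euler characteristic of the Milnor fibre at $p$. It vanishes off
$\Crit f$. On $\Crit f$ it is $(-1)^{\dim}$ times the Behrend function,
where $\dim$ is the dimension of the manifold \cite[\S4]{JS}. The orbit of
a nilpotent representation meets every neighbourhood of $0$. So (T1) and
(T2) give, for $M\in\cN$ of dimension $m$,
\begin{equation}\label{eqn:nu}
 \nu(\Phi(M))=(-1)^{\langle m,m\rangle}\varphi_{f_m}(M).
\end{equation}

Let $H(\cN)=\bigoplus_mH(\cN)_m$ be the motivic Hall algebra of $\cN$ over
$\bQ((\hbar))$.

\begin{lemma}\label{lemma:hom}
The map $\Theta:H(\cN)\to H[y]$, given on $H(\cN)_m$ by
\[
 \Theta(a)=\bL^{-\rho(m,m)}\,\Phi_*(a)\,y^m,
\]
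is a ring homomorphism.
\end{lemma}

\begin{proof}
Let $M,M'\in\cN$ have dimensions $m,m'$ and Maurer--Cartan elements
$u,u'$. The groups $\Ext^*(\Phi M',\Phi M)$ are the cohomology of
$C^*=\Ext^*(F^{m'},F^m)$ with the twisted differential
\[
 \xi\mapsto\sum\pm\,\mathfrak m_k(u,\dots,u,\xi,u',\dots,u').
\]
Let $Z^1\subset C^1$ be the cocycles. They are exactly the $\xi$ for which
the block triangular element with diagonal $u,u'$ and corner $\xi$ solves
the Maurer--Cartan equation. Its image under $\Phi$ is the extension with
class $[\xi]$. So the stack of extensions of $\Phi M'$ by $\Phi M$ has
class
\[
 \bL^{-\dim C^0}[Z^1\to\cM]=\bL^{-m\cdot m'-\rho(m',m)}[Z^1\to\cM].
\]
An extension of $M'$ by $M$ in $\cN$ is given by $\xi\in Z^1$ and by
arbitrary corner entries for the new arrows. The latter form a vector
space of dimension $\rho(m,m')$. The changes of splitting form a vector
group of dimension $m\cdot m'$. So the image under $\Phi_*$ of this stack
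of extensions is
\[
 \bL^{-m\cdot m'+\rho(m,m')}[Z^1\to\cM].
\]

The same computation applies to families of $M$ and $M'$ over varieties,
after stratifying the product of the bases so that all these spaces form
vector bundles; compare \cite[\S6]{B1}. Classes of such families span
$H(\cN)$, since $[G_m]$ is invertible. Hence
\[
 \Phi_*(a*a')=\bL^{\rho(m,m')+\rho(m',m)}\,\Phi_*(a)*\Phi_*(a')
\]
for $a\in H(\cN)_m$ and $a'\in H(\cN)_{m'}$. This is the assertion.
\end{proof}

Let $Y_m$ be the smooth variety of representations of $\Gamma$ of dimension
$m$ equipped with two vectors at each vertex, which together generate the
representation. Let $Y_m^{\cN}\subset Y_m$ be the locus where the
representation lies in $\cN$. Put $D=2\sum_iy_i\,\partial/\partial y_i$.
The next lemma is a numerical form of an argument of Davison and Meinhardt
\cite{DM}.

\begin{lemma}\label{lemma:framed}
There is an integral series $\cW'$ such that
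\[
 \sum_my^m\int_{Y^{\cN}_m}\nu(\Phi(M))\,de=\exp(D\cW').
\]
\end{lemma}

\begin{proof}
Let $V_m=\mathrm{Rep}_m/\!\!/G_m$, and let $\varpi_m:Y_m\to V_m$ be the
natural proper map. The direct sum maps $V_m\times V_{m'}\to V_{m+m'}$ are
finite, and pushforward along them makes the constructible functions on
$\bigsqcup_mV_m$ a ring. Let $\psi_k$ be pushforward along
$M\mapsto M^{\oplus k}$. Since $\Gamma$ is symmetric, the main theorem of
\cite{MR} and the formula for framed moduli spaces proved there apply. On
Euler characteristics of stalks they say that
\begin{equation}\label{eqn:MR}
 \sum_m(-1)^{\langle m,m\rangle}(\varpi_m)_*1
 =\exp\Bigl(\sum_{k\geq1}\sum_{m\neq0}\frac{2|m|}{k}\,\psi_k(\iota_m)\Bigr)
\end{equation}
for integer-valued constructible functions $\iota_m$ on $V_m$. Up to sign,
$\iota_m$ comes from the intersection complex of $V_m$ if there is a simple
representation of dimension $m$, and it is zero otherwise.

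The function $f_m$ descends to a holomorphic function near $0\in V_m$. For
a constructible function $\alpha$ on $V_m$, put
\[
 v(\alpha)=\Bigl(\alpha(0)-\int_{\mathrm{MF}}\alpha\,de\Bigr)y^m,
\]
where $\mathrm{MF}\subset V_m$ is the Milnor fibre of $f_m$ at $0$.
Vanishing cycles commute with proper pushforward. The trace of a potential
is additive under direct sums, and only $(0,0)$ maps to $0$ under direct
sum. So the Thom--Sebastiani theorem \cite{Ma} shows that $v$ is a ring
homomorphism. As $f_{km}(M^{\oplus k})=kf_m(M)$, the monomial
$v(\psi_k\alpha)$ is $v(\alpha)$ with $y^m$ replaced by $y^{km}$. Finally,
\[
 v\bigl((\varpi_m)_*1\bigr)
 =y^m\int_{\varpi_m^{-1}(0)}\varphi_{f_m}\,de
 =y^m\int_{Y_m^{\cN}}\varphi_{f_m}\,de .
\]
Write $v(\iota_m)=c_my^m$, so that $c_m\in\bZ$. Apply $v$ to
\eqref{eqn:MR} and use \eqref{eqn:nu}. We obtain the lemma with
$\cW'=\sum_mc_m\Li_2(y^m)$.
\end{proof}

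\subsection{Main results}

\begin{thm}\label{thm:integral}
$b(F)\in\bZ$ for every nonzero sheaf $F$ on $X$.
\end{thm}

\begin{proof}
Let $F_1,\dots,F_l$ be the distinct indecomposable summands of $F$, and
put $A=\sum_m\delta_{F^m}y^m$. By \eqref{eqn:epsF},
$\log A=\sum_{m\ne0}\epsilon_{F^m}y^m$. So $A$ is semi-classical, and
\[
 \cW(A)=\sum_{m\neq0}\bar b(F^m)\,y^m=\sum_{m\neq0}b(F^m)\Li_2(y^m).
\]
We must show that $\cW(A)$ is integral.

Let $\delta_m\in H(\cN)_m$ be the class of $BG_m$ at the semisimple
object, and $1_m$ the class of the stack of all objects of dimension $m$.
In the completion of $H(\cN)$ we have two standard identities:
\begin{align}
 \Bigl(\sum_m(-1)^{|m|}\bL^{\sum_i\binom{m_i}{2}}\delta_m\Bigr)
 *\sum_m1_m&=1,\label{eqn:mobius}\\
 \Bigl(\sum_m[Y_m^{\cN}]\Bigr)*\sum_m1_m&=\sum_m\bL^{2|m|}1_m .
 \label{eqn:hilb}
\end{align}
For the first, the semisimple subobjects of an object form a product of
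Grassmannians of its socle, and
$\sum_j(-1)^j\bL^{\binom j2}[\mathrm{Gr}(j,d)]=0$ for $d>0$. For the
second, pass to the subobject generated by the given vectors.

Apply $\Theta$, and put $A_{\cN}=\sum_m\Theta(1_m)$. By \eqref{eqn:aut},
$\Theta(\delta_m)=\delta_{F^m}y^m$. So \eqref{eqn:mobius} says that
$A_{\cN}^{-1}=A^{\tau,\lambda}$, where $\tau(m,m)=\sum_im_i^2$ and
$\lambda(m)=-|m|/2$. By Theorem \ref{thm:twist}, $A_{\cN}$ is
semi-classical, and it suffices to show that $\cW(A_{\cN})$ is integral.

By \eqref{eqn:hilb},
\[
 \sum_m\Theta[Y_m^{\cN}]=A_{\cN}(\bL^2y)*A_{\cN}(y)^{-1}.
\]
The series $\log A_{\cN}(\bL^2y)-\log A_{\cN}(y)$ is regular, and $I$ sends
it to $D\cW(A_{\cN})$. By Lemma \ref{lemma:ratio}, $I$ sends the right side
above to $\exp(D\cW(A_{\cN}))$. By Lemma \ref{lemma:framed}, it sends the
left side to $\exp(D\cW')$. Hence $\cW(A_{\cN})=\cW'$ is integral.
\end{proof}

\begin{thm}\label{thm:main}
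The function $b$ is locally constructible and takes integer values. On
indecomposable sheaves it equals $\nu$. For every $\beta\neq0$ there is an
identity of Laurent series in $q$
\begin{equation}\label{eqn:main}
 \sum_{g\geq0}\widehat N^g_\beta\,(q^{1/2}-q^{-1/2})^{2g-2}
 =\sum_{n\in\bZ}q^n\int_{\cU_{\beta,n}}b(F)\,h^0(F)\,de .
\end{equation}
\end{thm}

\begin{proof}
The statements about $b$ are Proposition \ref{prop:measure}, Theorem
\ref{thm:integral} and \eqref{eqn:indec}. Write $L_\beta(q)$ for the left
side of \eqref{eqn:main}. It is a finite sum by \cite{DIW}, hence a
rational function.

By \cite{B2}, each coefficient of $Q^\beta$ in $Z(q,Q)$ is a rational
function of $q$. By Pardon's theorem \cite{Pa}, the substitution
$q=e^{\sqrt{-1}\,t}$ turns $Z$ into the exponential of the left side of
\eqref{eqn:GV}. It also turns $(q^{1/2}-q^{-1/2})^2$ into
$-(2\sin\frac t2)^2$. Therefore
\[
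 \log Z(q,Q)=\sum_{k\geq1}\frac1k\sum_{\beta\neq0}L_\beta(q^k)\,Q^{k\beta}.
\]
Expand at $q=0$ and compare with Theorem \ref{thm:pairs} for $\cT=\cU$.
Then \eqref{eqn:main} follows by induction on the degree of $\beta$.
\end{proof}

\begin{cor}\label{cor:explicit}
Let $W^r_{\beta,n}=\{F\in\cU_{\beta,n}:h^0(F)\geq r\}$, and let
$B_{\beta,n}=\sum_{r\geq1}\int_{W^r_{\beta,n}}b\,de$. Then
\[
 \widehat N^0_\beta=B_{\beta,1}-B_{\beta,-1},\qquad
 \widehat N^{g}_\beta=\sum_{k\geq g-1}c(k,g-1)\,B_{\beta,-k}\quad(g\geq1),
\]
where $c(0,0)=1$ and $c(k,j)=\frac{2k}{k+j}\binom{k+j}{2j}$ for $k\geq1$.
\end{cor}

\begin{proof}
The coefficient of $q^n$ in \eqref{eqn:main} is $B_{\beta,n}$. Put
$x=q-2+q^{-1}$. The genus zero term is
$\widehat N^0_\beta\sum_{n\geq1}nq^n$, and the other terms are Laurent
polynomials invariant under $q\mapsto q^{-1}$. This gives the first
formula, and also
\[
 \sum_{g\geq1}\widehat N^g_\beta x^{g-1}
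 =B_{\beta,0}+\sum_{k\geq1}B_{\beta,-k}(q^k+q^{-k}).
\]
Now use the Chebyshev expansion $q^k+q^{-k}=\sum_jc(k,j)x^j$.
\end{proof}

\begin{remark}
If $Z$ is the set of semistable sheaves with given invariants, then
$\epsilon_Z$ is the element used in \cite{JS}, and $-\int_Z\bar b\,de$ is
the generalized Donaldson--Thomas invariant. So $-b$ is an integer density
for the BPS numbers of \cite{JS}, and the same density serves every
polarization. Theorem \ref{thm:main} says that its moments against $h^0$
give the invariants of all genera.
\end{remark}

\section{Some examples}

\subsection{Local surfaces}

Let $S$ be a smooth projective surface with canonical bundle $K$. The total
space $K_S$ is not compact, so we give a separate argument. In this
section sheaves live on $S$, and $[\,\cdot\,]$ is the virtual Poincar\'e
series. Torsion classes and $\cU$ are defined as before, and Lemma
\ref{lemma:U} holds with the same proof.

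Let $F_1,\dots,F_l$ be pairwise non-isomorphic indecomposable sheaves, of
classes $\beta_i$. Define $\bar b_S$ and $b_S$ by
\begin{equation}\label{eqn:bS}
 \sum_{m\neq0}\bar b_S(F^m)y^m=\sum_{m\neq0}b_S(F^m)\Li_2(y^m)
 =\lim_{\hbar\to0}\hbar\log\sum_m
 \frac{(-\bL^{1/2})^{-[F^m]^2}}{[\Aut F^m]}\,y^m ,
\end{equation}
where $[F^m]^2$ is the self-intersection of the curve class. By
\eqref{eqn:aut}, the last sum equals
\[
 \sum_m\frac{(-\bL^{1/2})^{-\sum a_{ij}m_im_j}\;y^m}
 {\prod_i\prod_{j=1}^{m_i}(1-\bL^{-j})},\qquad
 a_{ij}=\beta_i\cdot\beta_j+\hom(F_i,F_j)+\hom(F_j,F_i).
\]
For $a_{ij}=0$ the limit would be $\sum_i\Li_2(y_i)$, by Euler's identity.
So Theorem \ref{thm:twist}, applied to scalar series, shows that the limit
exists and that $b_S(F^m)$ is an integer. It depends only on $m$ and
$(a_{ij})$. For instance,
\begin{gather*}
 b_S(F_1)=(-1)^{K\cdot\beta_1},\qquad
 b_S(F_1\oplus F_2)=-(-1)^{K\cdot(\beta_1+\beta_2)}a_{12},\\
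 b_S(F_1^{\oplus2})=\tfrac14\bigl(1-2a_{11}-(-1)^{a_{11}}\bigr).
\end{gather*}

A \emph{chain} is a finite, possibly empty, sequence of nonzero sheaves
$G_0,G_1,\dots$ with generically surjective maps $\cO_S\to G_0$ and
$G_i\otimes K^{-1}\to G_{i+1}$. Chains are the stable pairs on $K_S$ fixed
by scaling the fibres. For a closed subset $S_0\subset S$, let
$\Ch_{\beta,n}$ be the space of chains supported in $S_0$ with total
invariants $(\beta,n)$.

\begin{prop}\label{prop:chain}
Let $\cT$ be a torsion class of sheaves supported in $S_0$. Suppose it
contains every term of every chain supported in $S_0$ of total degree at
most $d$. Then, up to degree $d$,
\[
 \log\sum_{\beta,n}(-1)^{K\cdot\beta}e(\Ch_{\beta,n})\,q^nQ^\beta
 =\sum_{\beta\neq0,\,n}q^nQ^\beta\int_{\cT_{\beta,n}}\bar b_S\,h^0\,de .
\]
\end{prop}

\begin{proof}
Give a sheaf with invariants $(\beta,n)$ the weight
$(-\bL^{1/2})^{-\beta^2}q^nQ^\beta$. For a coherent sheaf $V$, let $T(V)$
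be the weighted class of the stack of maps $V\to G$ with $G\in\cT$. Factor
such a map through $G'\subset G$ as in \eqref{eqn:sat}, and put
$G''=G/G'$. By Riemann--Roch and Serre duality,
\[
 \ext^1(G'',G')-\hom(G'',G')
 =\beta'\cdot\beta''+\hom(G'\otimes K^{-1},G'').
\]
The stack of extensions contributes $\bL$ to this power. The first term on
the right turns the weight of $G$ into the product of the weights of $G'$
and $G''$. The second accounts for a map $G'\otimes K^{-1}\to G''$.

So $T(V)$ is $T(0)$ plus the weighted class of the generically surjective
maps $V\to G'\neq0$, each counted with the factor $T(G'\otimes K^{-1})$.
This also holds in families of $V$. Start from $V=\cO_S$ and iterate. Up
to degree $d$, we find that $T(\cO_S)/T(0)$ is the class of the space of
chains, weighted by the product of the weights of their terms. Since
$\beta^2\equiv K\cdot\beta \pmod 2$, its value at $\hbar=0$ is the series
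under the logarithm in the statement.

On the other hand, take $k=1$ and $w(\beta)=-\beta^2/2$ in Theorem
\ref{thm:nopole}. As in the proof of Proposition \ref{prop:measure}, that
theorem and the Fubini theorem show that $\bar b_S$ is locally
constructible, and that
\begin{equation}\label{eqn:measureS}
 (-1)^{K\cdot\beta}\lim_{\hbar\to0}\hbar\,[\pi_w(Z)]=\int_Z\bar b_S\,de
\end{equation}
for any constructible set $Z$ of sheaves of class $\beta$. Because $h^0$ is
additive on direct sums,
\[
 \log T(\cO_S)-\log T(0)=\sum_{\beta\ne0,\,n,\,r}(-1)^{K\cdot\beta}
 (\bL^r-1)\,[\pi_w(\cT^r_{\beta,n})]\,q^nQ^\beta .
\]
Letting $\hbar\to0$ finishes the proof.
\end{proof}

\begin{thm}\label{thm:surface}
Let $S$ be a smooth toric Fano surface. Then for every $\beta\neq0$
\[
 \sum_{g\geq0}\widehat N^g_\beta(K_S)\,(q^{1/2}-q^{-1/2})^{2g-2}
 =\sum_nq^n\int_{\cU_{\beta,n}}b_S(F)\,h^0(F)\,de .
\]
\end{thm}

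\begin{proof}
The term $G_i$ of a chain receives a generically surjective map from the
globally generated bundle $K^{-i}$, so it lies in $\cU$. Thus Proposition
\ref{prop:chain} applies with $S_0=S$ and $\cT=\cU$.

The stable pairs on $K_S$ fixed by the three-dimensional torus are
isolated, and each contributes the sign $(-1)^{n+K\cdot\beta}$. Their
series is the topological vertex amplitude, that is, the exponential of
\eqref{eqn:GV} for $K_S$; see \cite{MNOP,PT2,LLLZ}. Their number is
$e(\Ch_{\beta,n})$. So the left side of Proposition \ref{prop:chain} is
$\log Z(q,Q)$. The sum over $g$ is finite by \cite{Pe}. We conclude as in
Theorems \ref{thm:pairs} and \ref{thm:main}.
\end{proof}

Take $S=\bP^2$ and degree $d$. By Lemma \ref{lemma:U}, the least Euler
characteristic of a sheaf in $\cU$ is $d(3-d)/2$. It is attained only by
structure sheaves of curves, for which $h^0=1$ and $b_S=(-1)^d$. So the top
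genus is $(d-1)(d-2)/2$, and the invariant there is
$(-1)^d(d+1)(d+2)/2$, as found in \cite[Theorem 6.1]{Pe}.

Decomposable sheaves first matter for $d=n=2$, where $h^0=2$ throughout.
A smooth conic carries one sheaf, and smooth conics have $e=0$. A pair of
distinct lines carries two nonsplit extensions, of weight $1$, and one
direct sum, of weight $-1$. A double line carries a $\bP^1$ of nonsplit
extensions, of weight $1$, and one direct sum, of weight $-1$. Each of
these two families of conics has $e=3$. The integral is $2(3+3)=12$. This
is the coefficient of $q^2$ in $6q/(1-q)^2$, as required by $N^0_2=-6$.

\subsection{Local curves}

Let $C$ be a smooth projective curve of genus $g\geq1$. Let $\Ind_{r,n}$ be
the set of isomorphism classes of indecomposable vector bundles $E$ on $C$
with rank $r$ and $\chi(E)=n$. Let $\mathsf E_r(q)$ be the $E$-polynomial
of the twisted character variety
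\[
 \Bigl\{(A_i,B_i)\in\GL_r(\bC)^{2g}:\
 \prod_i[A_i,B_i]=e^{2\pi\sqrt{-1}/r}\Bigr\}/\!\!/\GL_r(\bC).
\]

\begin{thm}\label{thm:curve}
For every $r\geq1$,
\[
 \sum_nq^n\int_{\Ind_{r,n}}h^0(E)\,de
 =\frac{q^{(1-g)r^2}\,\mathsf E_r(q)}{(1-q)^2}.
\]
\end{thm}

\begin{proof}
Call the left side $\zeta_r(q)$. Take $S=C\times\bP^1$ and
$S_0=C\times\{0\}$. A sheaf supported in $S_0$ is a vector bundle $E$ on
$C$ with a nilpotent endomorphism $\theta$. All intersection numbers
vanish. Fix a bound $d$ on the rank. Let $\cT$ consist of the $(E,\theta)$
for which all Harder--Narasimhan slopes of $E$ are at least $-c$.

The bundle underlying the term $G_i$ of a chain is generically a quotient
of a sum of copies of $K_C^{-i}$. Consecutive Harder--Narasimhan slopes of
an indecomposable bundle differ by at most $2g-2$. So for large $c$,
Proposition \ref{prop:chain} applies up to rank $d$, and $\cT$ contains
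every indecomposable bundle of rank at most $d$ with a nonzero section.

Consider the chains which are fixed by scaling $\theta$. They are given by
a partition $\lambda$ and line bundles $K_C^{-i}(D_{ij})$ indexed by its
boxes $(i,j)$, with $i,j\geq0$. The divisors $D_{ij}$ are effective and
weakly increasing in $i$ and $j$. At each point of $C$ their multiplicities
form a reverse plane partition. By the hook formula
\cite[Theorem 7.22.1]{St}, the Euler characteristics of the spaces of
chains have the generating series
\[
 Z_C=\sum_\lambda Q^{|\lambda|}\prod_{(i,j)\in\lambda}
 q^{(1-g)(2i+1)}\bigl(1-q^{h(i,j)}\bigr)^{2g-2},
\]
where $h(i,j)$ is the hook length.

Next we integrate $\bar b_S$ over $\theta$ for a fixed bundle
$E=\bigoplus_iE_i^{\oplus m_i}$, with the $E_i$ distinct and
indecomposable. This is the computation of Hua \cite{Hu} and Schiffmann
\cite{Sc}. An endomorphism is nilpotent if and only if it is nilpotent
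modulo the radical, and the nilpotent $k\times k$ matrices have class
$\bL^{k^2-k}$. So by \eqref{eqn:measureS} the integral is the coefficient
of $y^m$ in
\[
 \lim_{\hbar\to0}\hbar\log\prod_i\sum_{k\geq0}
 \frac{\bL^{k^2-k}}{[\GL_k]}\,y_i^k=\sum_i\Li_2(y_i).
\]
It is $1/k^2$ if $E$ is a sum of $k$ copies of one indecomposable bundle,
and zero otherwise. Since $d$ was arbitrary, Proposition \ref{prop:chain}
gives
\[
 \log Z_C=\sum_{k,r\geq1}\frac1k\,\zeta_r(q^k)\,Q^{kr}.
\]
Hausel and Rodriguez-Villegas \cite[\S3.5]{HRV} prove the same identity
with $q^{(1-g)r^2}\mathsf E_r(q)/(1-q)^2$ in place of $\zeta_r(q)$. The
theorem follows by induction on $r$.
\end{proof}

For $g=r=2$ the series begins with $q^{-4}-2q^{-3}$. These two terms come
from the nonsplit extensions of $K_C^{-1}$, and of $K_C^{-1}(p)$ with
$p\in C$, by $\cO_C$. All of these bundles are unstable. Sums of sections
over semistable bundles lead instead to the zeta functions studied by Weng
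\cite{We} and Mozgovoy--Reineke \cite{MoR}.

\appendix

\section{}

\begin{thm}\label{thm:cumulant}
For $a\geq1$ let $p_a$ be a rational polynomial in $c$ variables, of degree
at most $a+1$ and without constant term. For $J\subset\{1,\dots,c\}$, with
indicator vector $1_J$, put $U(J)=\exp\sum_{a\geq1}\hbar^ap_a(1_J)$. Then
\[
 \sum_\Pi(-1)^{|\Pi|-1}(|\Pi|-1)!\prod_{J\in\Pi}U(J)
 \equiv0\pmod{\hbar^{c-1}},
\]
where $\Pi$ runs over the partitions of the set $\{1,\dots,c\}$.
\end{thm}

\begin{proof}
On $\{0,1\}^c$, each $p_a$ agrees with a combination of squarefree
monomials of degree between $1$ and $a+1$. Hence
\[
 U(J)=\prod_{\emptyset\neq K\subset J}(1+z_K),\qquad
 z_K\in\hbar^{|K|-1}\Lambda .
\]
Expand the sum in the statement as a polynomial in the $z_K$. Let
$\mathcal K$ be a collection of nonempty subsets of $\{1,\dots,c\}$, viewed
as a hypergraph on this set. The monomial $\prod_{K\in\mathcal K}z_K$
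occurs in the term of $\Pi$ exactly when each $K\in\mathcal K$ lies in a
block. Such $\Pi$ are the partitions of the set of connected components of
$\mathcal K$.

If there are $j$ components, the coefficient of the monomial is therefore
$j!$ times the coefficient of $z^j$ in $\log(e^z)$. It vanishes unless
$j=1$. A connected hypergraph on $c$ vertices satisfies
$\sum_{K\in\mathcal K}(|K|-1)\geq c-1$. So every surviving monomial is
divisible by $\hbar^{c-1}$.
\end{proof}

\end{document}
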